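\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fp}{\mathfrak p}
\newcommand{\bh}{\mathbf h}
\newcommand{\ve}{\varepsilon}
\newcommand{\sm}[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cor}{cor}
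\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Nm}{Nm}

\begin{document}

\title{The main conjecture for the adjoint of a modular form}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent Throughout, $f$ is a newform without complex multiplication, of even weight $k\ge2$ on $\Gamma_0(N)$ and with Fourier coefficients $a_n$, and $p>\max(k,3)$ is a prime not dividing $N$. We identify $\mathbb C$ with $\overline\Q_p$. Let $K/\Q_p$ be a finite extension containing the $a_n$, with ring of integers $\cO$ and uniformizer $\varpi$, and let $\rho:G_\Q\to\GL_2(\cO)$ be the representation with $\tr\rho(\Frob_\ell)=a_\ell$ for $\ell\nmid Np$ (arithmetic Frobenius). We assume that
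\begin{quote}
$a_p$ is a unit, and $\bar\rho=\rho\bmod\varpi$ is absolutely irreducible over $\Q\bigl(\sqrt{(-1)^{(p-1)/2}p}\,\bigr)$.
\end{quote}
Write $\alpha$ for the unit root of $x^2-a_px+p^{k-1}$ and $\beta$ for the other root.

Let $\Q_\infty=\bigcup\Q_n$ be the cyclotomic $\Z_p$-extension, $\Gamma$ its group and $\Lambda=\cO[[\Gamma]]$. Put $W=\ad^0\rho\otimes K/\cO$. On a decomposition group at $p$ we take $\rho$ upper triangular with unramified quotient; the strictly upper triangular and the upper triangular matrices then give submodules $W^+\subset W^0\subset W$. Greenberg's Selmer group consists of the classes in $H^1(\Q_\infty,W)$ which are unramified away from $p$ and die in $H^1(I_p,W/W^+)$. Let $X$ be its Pontryagin dual, and let $X^*$ be defined in the same way from the Tate dual $W(1)$ and its submodule $W^0(1)$.

On the analytic side, let $\Omega=\langle f,f\rangle/\eta$ be the canonical period, where the Petersson norm and the congruence number $\eta$ are both taken on $\Gamma_1(N)$. The $p$-adic $L$-function of Coates and Schmidt is the element $\cL\in\Lambda\otimes K$ whose value at a character $\chi$ of $\Gamma$ of conductor $p^r>1$ is
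\begin{equation}\label{interp}
\chi(\cL)=\frac{(k-1)!}{2^{2k+1}}\Bigl(\frac{p^{k-1}}{\alpha^2}\Bigr)^r\tau(\chi)^2\,
\frac{L(1,\ad f\otimes\chi^{-1})}{\pi^{k+1}\,\Omega}\,,
\end{equation}
with $\tau(\chi)$ the Gauss sum and $L(s,\ad f)=L(s+k-1,\mathrm{Sym}^2f)$ (see [Sc], [LZ1, Theorem 2.3.2], [LZ2, \S2.3]).

\begin{theorem}\label{A}
$X$ is a torsion $\Lambda$-module, and \ $\mu(X)=\mu(\cL)$, \ $\lambda(X)=\lambda(\cL)$.
\end{theorem}

\begin{theorem}\label{B}
Suppose in addition that $K=\Q_p(a_n:n\ge1)$ is unramified over $\Q_p$ and that $\rho(G_{\Q^{\rm ab}})=\SL_2(\cO)$. Then the main conjecture for $\ad f$ holds\footnote{We let $\Gamma$ act on $X^*$ as in [LZ2, \S2.4], where the conjecture is stated in this form.}:
$$\mathrm{char}_\Lambda(X^*)=\cL\,\Lambda\,.$$
\end{theorem}

In particular, the main conjecture holds for the symmetric square of an elliptic curve over $\Q$ at every good ordinary prime $p\ge5$ at which $\bar\rho$ is surjective. For a curve without complex multiplication these are all but finitely many of the ordinary primes. Nothing is assumed about the vanishing of $\mu$ or about the order of the trivial zero.

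The conjecture goes back to Coates and Schmidt [CS] and Greenberg [Gr]. Over $\Q$ itself the order of the Selmer group is known from the work of Hida, Wiles, Taylor--Wiles and Diamond--Flach--Guo [Hi1, Wi2, DFG]. The closest result over $\Q_\infty$ is due to Loeffler and Zerbes [LZ2]: under the hypotheses of Theorem \ref{B}, $\mathrm{char}(X^*)$ divides $p^t\cL$ for some unspecified $t$. We use their theorem to pass from Theorem \ref{A} to Theorem \ref{B}, and nowhere else. Another Euler system has been announced by Sangiovanni Vincentelli and Skinner, and a lower bound for the Selmer group was announced in an unpublished preprint of Urban (see [LZ2, \S1.3]); neither is used here.

Theorem \ref{A} comes from an exact class number formula for $\ad f$ over every layer $\Q_n$ (Proposition \ref{cnf}). Hida [Hi3] and Urban [Ur] have studied $X$ through the base changes of $f$ to these fields. The difficulty in reaching $\cL$ that way is that congruence numbers over $\Q_n$ involve the periods of the base change instead of those of $f$; for quadratic base change the two have been compared by Tilouine and Urban [TU]. We avoid periods over $\Q_n$ altogether. The class number formula amounts to saying that a certain linear form, built from a product of two Hilbert Eisenstein series, takes a unit value on the determinant of a matrix of relations of a deformation ring. We show that this value is congruent modulo $\varpi$ to the $p^n$-th power of its counterpart over $\Q$. The congruence between the Fourier coefficients is obtained by counting Galois orbits, as in Ritter and Weiss [RW, Lemma 9]; read in terms of Hecke operators it is a form of the Brauer homomorphism of Treumann and Venkatesh [TV]. The determinant is the one familiar from the numerical criterion of Wiles and Lenstra [Wi2, Le].

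The paper is arranged as follows. The commutative algebra is in \S1. In \S2 we choose the characters of the Eisenstein series, and in \S3 we relate deformation rings to Selmer groups. The Eisenstein series, their congruence and their Rankin--Selberg integral are the subject of \S4. The theorems are proved in \S5, and \S6 comments on their hypotheses.

We normalize $\ord(p)=1$, measure $\mu$-invariants by $\ord$, and write $x\sim y$ if $x/y$ is a $p$-adic unit. For a finite $\cO$-module $C$ put $\ord C=\mathrm{length}(C)\ord(\varpi)$. Theorem \ref{A} is insensitive to enlarging $K$.

\section{A congruence for determinants}

Let $G$ be a finite $p$-group of order $d$. Unless stated otherwise, congruences are modulo $\varpi$. Suppose that $G$ acts on a finite set $I$, that $u:I\to\cO$ is constant on orbits, and that $u(i)\equiv u'(i)^d$ for the fixed points $i\in I^G$. All other orbits have length divisible by $p$, so
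\begin{equation}\label{orbit}
\sum_{i\in I}u(i)\equiv\Bigl(\sum_{i\in I^G}u'(i)\Bigr)^d.
\end{equation}
For a finite set $Q$ put
$$P=\cO[[x_{\ell,\sigma}:\ell\in Q,\ \sigma\in G]]\,,\qquad P'=\cO[[x_\ell:\ell\in Q]]\,,$$
and let $G$ act on $P$ by $\sigma x_{\ell,\tau}=x_{\ell,\sigma\tau}$. We have the ring homomorphism $\res:P\to P'$, $x_{\ell,\sigma}\mapsto x_\ell$, and the multiplicative map $\Nm:P'\to P$, $\Nm b=\prod_\sigma b((x_{\ell,\sigma})_\ell)$. The constant term of a power series is denoted by $\ve$.

\begin{lemma}\label{basis}
Let $J$, $J'$ be $\cO$-valued linear forms on the polynomial rings $\cO[x_{\ell,\sigma}]$, $\cO[x_\ell]$, with $J$ invariant under $G$. If $J(\Nm b)\equiv J'(b)^d$ for all $b$ in some $\cO$-basis of $\cO[x_\ell]$, then the same is true for all $b\in\cO[x_\ell]$.
\end{lemma}

\begin{proof}
Write $b=\sum c_ib_i$ in the basis. Then $J(\Nm b)$ expands into a sum over the maps from $G$ to the set of indices. The maps fixed by $G$ are the constant ones, and they contribute $c_i^dJ(\Nm b_i)$. Apply (\ref{orbit}).
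\end{proof}

Let $\fa\subset\ker\ve$ be a $G$-stable ideal of $P$. Put $R=P/\fa$ and $R'=P'/\res(\fa)$; thus $R'$ is the largest quotient of $R$ on which $G$ acts trivially. Let $\wp\subset R$ and $\wp'\subset R'$ be the kernels of $\ve$, and put $C=\wp/\wp^2$, $C'=\wp'/\wp'^2$.

\begin{proposition}\label{ascent}
Let $J:R\to\cO$ and $J':R'\to\cO$ be continuous linear forms and let $Z,Z'\in\overline\Q_p^{\,\times}$. Assume that
\begin{enumerate}
\item[(i)] $J$ is $G$-invariant and $J(\Nm b)\equiv J'(b)^d$ for all monomials $b\in P'$;
\item[(ii)] $J(t)=\ve(t)Z$ if $t\wp=0$, and $J'(t)=\ve(t)Z'$ if $t\wp'=0$;
\item[(iii)] $C'$ is finite and $\ord C'\le-\ord Z'$.
\end{enumerate}
Then $C$ is finite and $\ord C=-\ord Z$.
\end{proposition}

\begin{proof}
Take as many elements of $\fa$ as there are variables, and write them as $Ax$, with $A$ a square matrix over $P$ and $x$ the column of variables. Then $\det A$ annihilates $\wp$, so $\ve(\det A)Z\in\cO$ by (ii). Now $C$ is the free $\cO$-module on the variables modulo the linear parts of the elements of $\fa$. Hence the numbers $\ve(\det A)$ generate $\Fitt_\cO(C)$, and $\Fitt_\cO(C)Z\subset\cO$. It therefore suffices to find one $A$ for which $J(\det A)$ is a unit.

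The same argument for $R'$, together with (iii), gives $\Fitt_\cO(C')Z'=\cO$. Since $C'$ is finite, the linear parts of the elements of $\res(\fa)$ form a free $\cO$-module of rank $|Q|$. Choose $r_j\in\fa$, for $j\in Q$, such that the linear parts of the $\res r_j$ are a basis of it, and write
$$r_j=\sum_{\ell,\tau}a_{j,\ell,\tau}\,x_{\ell,\tau}\,,\qquad a_{j,\ell,\tau}\in P\,.$$
Then $\res r_j=\sum_\ell A'_{j,\ell}\,x_\ell$ with $A'_{j,\ell}=\sum_\tau\res a_{j,\ell,\tau}$. The number $\ve(\det A')$ generates $\Fitt_\cO(C')$, so $J'(\det A')$ is a unit.

Over $P$ we use the relations $\sigma r_j$ and their matrix $A_{(j,\sigma),(\ell,\tau)}=\sigma(a_{j,\ell,\sigma^{-1}\tau})$. An element of $G$ acts on $A$ by permuting rows and columns in the same way, so $\det A$ is $G$-invariant. The matrix $\res A$ describes right multiplication by $(\sum_\tau\res(a_{j,\ell,\tau})\tau)_{j,\ell}$ on $P'[G]^Q$. As a right module over itself, $(\cO/\varpi)[G]$ has a composition series with $d$ trivial factors. Hence $\res A$ is, modulo $\varpi$, conjugate to a block triangular matrix with $d$ diagonal blocks $A'$, and
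$$\res(\det A)\equiv(\det A')^d.$$
Write $\det A=\sum c_mm$ and $\det A'=\sum c'_bb$ in terms of monomials. The monomials of $P$ fixed by $G$ are the $\Nm b$, and $c_m$, $\res m$ and $J(m)$ are constant on orbits. So $\res(\det A)\equiv\sum_bc_{\Nm b}\,b^d$, which shows that $c_{\Nm b}\equiv(c'_b)^d$. By continuity only finitely many of the $J(m)$ and $J'(b)$ are nonzero modulo $\varpi$. Thus (i) and (\ref{orbit}) yield $J(\det A)\equiv J'(\det A')^d\not\equiv0$.
\end{proof}

\section{Auxiliary characters}

For cusps $r,s\in\mathbb P^1(\Q)$ and $H\in\cO[z]$ of degree at most $k-2$ put
$$I^\pm(r,s;H)=\int_r^sf(z)H(z)\,dz\pm\int_{-r}^{-s}f(z)H(-z)\,dz\,,$$
and choose the periods $\Omega^\pm$ so that the numbers $I^\pm(r,s;H)/\Omega^\pm$ generate $\cO$. Since $p>k$, $p\nmid N$ and $\bar\rho$ is irreducible, the cohomology of $X_1(N)$ is free over the Hecke algebra at $\bar\rho$ [FJ, Theorem 2.1]. Hida's formula for the congruence number [Hi1] therefore reads
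\begin{equation}\label{periods}
\Omega\sim\Omega^+\Omega^-.
\end{equation}
Put $[r]^\pm=I^\pm(r,\infty;1)/\Omega^\pm$. For a primitive Dirichlet character $\theta$ of sign $\pm$ and conductor $c$ prime to $N$, Birch's formula and the functional equation give
\begin{equation}\label{birch}
b(\theta):=\sum_{a\bmod c}\theta(a)[a/c]^\pm\ \sim\ \frac{\tau(\theta)L(1,f\otimes\theta^{-1})}{\pi\,\Omega^\pm}\ \sim\ \frac{c^{k-1}L(k-1,f\otimes\theta)}{\tau(\theta)\,\pi^{k-1}\Omega^\pm}\,,
\end{equation}
where the three terms vanish together. We also put $e_p(\theta)=(1-\theta(p)\alpha^{-1})(1-\theta(p)^{-1}p^{k-2}\alpha^{-1})$ if $p\nmid c$. The following lemma adds control of Euler factors, by an argument in the style of Ihara's lemma, to the non-vanishing argument of Ash and Stevens [AS].

\begin{lemma}\label{chars}
There are a prime $q\nmid Np$ and nontrivial characters $\psi_+,\psi_-$ modulo $q$, with $\psi_\pm(-1)=\pm1$, such that for $\psi=\psi_\pm$ the numbers $b(\psi)$, $e_p(\psi)$ and $1-a_\ell\psi(\ell)\ell^{1-k}$ for $\ell\mid N$ are all $p$-adic units.
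\end{lemma}

\begin{proof}
Let $\phi^\pm:\mathbb P^1(\Q)\to\overline{\mathbb F}_p$ be the reduction of $r\mapsto[r]^\pm$. It is nonzero, because the polynomials $(cz+d)^{k-2}$ with $\sm abcd\in\Gamma_0(N)$ span all polynomials of degree at most $k-2$ modulo $p$. Let $\mathcal V^\pm$ be the span of the functions $r\mapsto\phi^\pm(nr)$, where $n$ runs through the positive integers composed of primes dividing $Np$. Every $\phi\in\mathcal V^\pm$ satisfies $\phi(r+1)=\phi(r)$, $\phi(-r)=\pm\phi(r)$ and
$$a_\ell\,\phi(r)=\sum_{j\bmod\ell}\phi\Bigl(\frac{r+j}{\ell}\Bigr)+\ell^{k-2}\phi(\ell r)\qquad(\ell\nmid Np)\,.$$
Let $\Delta_\phi$ be the group of $\gamma\in\SL_2(\Q)$ for which $\phi\circ\gamma-\phi$ is a constant $h_\phi(\gamma)$. Then $h_\phi$ is a homomorphism which vanishes on every element fixing a cusp. As $(cz+d)^{k-2}\equiv1$ for matrices in $\Gamma(Np)$, we have $\Gamma(Np)\subset\Delta_{\phi^\pm}$. So each $\Delta_\phi$ contains a principal congruence subgroup.

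\smallskip\noindent
1. \emph{If $\phi\in\mathcal V^\pm$ is invariant under some $\Gamma(m)$, then $\phi=0$.} We may assume $Np\mid m$. For a prime $\ell\equiv1\bmod m$ take the $j$ above divisible by $m$. Then all cusps on the right are $\Gamma(m)$-equivalent to $r$, and so $a_\ell\phi=2\phi$. If $\phi\ne0$, it follows that $\bar\rho$ has trivial semisimplification over $\Q(\mu_m)$, which is impossible for an absolutely irreducible $\bar\rho$.

\smallskip\noindent
2. \emph{For $\ell\mid Np$ and $c\in\overline{\mathbb F}_p$ the operator $\phi(r)\mapsto\phi(\ell r)-c\,\phi(r)$ on $\mathcal V^\pm$ is injective.} This is clear for $c=0$. If $c\ne0$ and $\phi$ is in the kernel, then $\sm\ell001$ normalizes $\Delta_\phi$. The closure of $\Delta_\phi$ in $\SL_2$ of the finite ad\`eles is open, and hence contains $\SL_2(\Q_\ell)$. Since $\Delta_\phi$ contains a congruence subgroup, it is the group of rational points of its closure. So it meets $\SL_2(\Z[1/\ell])$ in a subgroup of finite index. That subgroup is finitely generated, so $h_\phi$ has finite image on it. By the congruence subgroup property of $\SL_2(\Z[1/\ell])$ (Mennicke, Serre [Se]), $h_\phi$ vanishes on some $\Gamma(m)$. Now 1.\ applies.

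\smallskip\noindent
3. The conditions on the Euler factors say that $\psi(\ell)^{-1}\not\equiv c$ for finitely many pairs $(\ell,c)$ with $\ell\mid Np$. Apply the corresponding operators of 2.\ to $\phi^\pm$. This gives nonzero functions $\phi_1^\pm$, whose homomorphisms $h^\pm$ are defined on a common $\Gamma(m)$ with $Np\mid m$ and are nonzero there by 1. A group is not the union of two proper subgroups, so there is a $\gamma=\sm{*}{u}{*}{v}\in\Gamma(m)$ with $h^+(\gamma)h^-(\gamma)\ne0$. It does not fix the cusp $0$, so $u\ne0$.

Choose a prime $q\equiv-v\bmod mu$; then $q\equiv-1\bmod m$ and $q\nmid u$. Lower triangular matrices in $\Gamma(m)$ take $\gamma0=u/v$ to $-u/q$, and $1$ to $-1/q$. Hence
$$\phi_1^\pm(-u/q)=\phi_1^\pm(0)+h^\pm(\gamma)\,,\qquad\phi_1^\pm(-1/q)=\phi_1^\pm(1)=\phi_1^\pm(0)\,.$$
So $a\mapsto\phi_1^\pm(a/q)$ is not constant on $(\Z/q)^\times$, a group of order prime to $p$. Thus $\sum_a\psi_\pm(a)\phi_1^\pm(a/q)\ne0$ for some nontrivial character $\psi_\pm$, necessarily of sign $\pm$. This sum is the reduction of $b(\psi_\pm)\prod_{(\ell,c)}(\psi_\pm(\ell)^{-1}-c)$.
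\end{proof}

We fix $q$ and $\psi_\pm$ from now on. Put $M=(Nq)^2$, let $S$ be the set of primes dividing $M$, and enlarge $\cO$ so that it contains the values of $\psi_\pm$ and the $M$-th roots of unity. A superscript $S$ on an $L$-function means that the Euler factors above $S$ are omitted; note that $p\notin S$.

Let $F=\Q_n$, with $n\ge0$. We write $G=\Gal(F/\Q)$, $d=p^n$, $\fo$ for the ring of integers, $D$ for the discriminant and $\fp$ for the prime above $p$, which has norm $p$. Put
$$B_F=\prod_{\pm}\prod_{\chi\in\hat G}L^S(k-1,f\otimes\psi_\pm\chi)\,,\qquad
\Theta_n=\Bigl(1-\frac{p^{k-2}}{\alpha^2}\Bigr)D^k\prod_{\chi\in\hat G}\frac{L^S(1,\ad f\otimes\chi)}{\pi^{k+1}\Omega}\,.$$
The first factor of $\Theta_n$ is nonzero, as $\alpha$ has complex absolute value $p^{(k-1)/2}$.

\begin{lemma}\label{units}
$B_F\sim D^{3-2k}(\pi^{2k-2}\Omega)^d$.
\end{lemma}

\begin{proof}
For $\psi=\psi_\pm$ there is an element of $\Lambda$ with value $e_p(\psi)b(\psi)$ at the trivial character and value $\alpha^{-r}b(\psi\chi)$ at each $\chi$ of conductor $p^r>1$ [MTT, I.10--14]. By Lemma \ref{chars} it is a unit, so all $b(\psi\chi)$ are units. So are the omitted Euler factors, because $\chi$ has $p$-power order. Now multiply (\ref{birch}) over the $\theta=\psi\chi$. The product of the conductors is $\sim D$ and that of the Gauss sums is $\sim D^{1/2}$. The lemma follows from (\ref{periods}).
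\end{proof}

\section{Deformations and Selmer groups}

Let $\cG_F$ be the Galois group over $F$ of the maximal extension of $\Q$ unramified outside $Mp\infty$, and let $G_\fp\supset I_\fp$ be the local Galois group at $\fp$ and its inertia group. Characters of $G_\fp$ are viewed as characters of $F_\fp^\times$, with uniformizers corresponding to arithmetic Frobenius elements. Let $\cU\simeq\Z_p^d$ be the group of principal units of $F_\fp$.

Since $G$ is cyclic of odd order, $\bar\rho$ stays absolutely irreducible on $\cG_F$. Since $p-1\nmid k-1$, exactly one of the two constituents of $\bar\rho|G_\fp$ is unramified. For a closed subgroup $Y\subset\cU$ let $R_Y$ be the universal $\cO$-algebra for deformations of $\bar\rho|\cG_F$ with determinant $\det\rho$ which have a free rank one $G_\fp$-quotient whose character $\xi$ lifts the unramified constituent and is trivial on $Y$. No condition is imposed above $S$.

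The kernel of such a quotient is an eigenline of any element of $I_\fp$ with distinct eigenvalues under $\bar\rho$, and is thus unique. So $R_Y$ is a quotient of the unrestricted deformation ring, and is topologically generated by traces [Ca]. The representation $\rho$ defines $\ve:R_Y\to\cO$. Put $C_Y=\ker\ve/(\ker\ve)^2$.

If $Y$ is $G$-stable, then $G$ acts on $R_Y$ by conjugating deformations. The next lemma is a case of Hida's control theorem (compare [Hi3]).

\begin{lemma}\label{descent}
Let $Y$ be $G$-stable and $Y'=N_{F/\Q}Y$. Restriction to $\cG_F$ identifies the ring $R_{Y'}$, formed over $\Q$, with the largest quotient of $R_Y$ on which $G$ acts trivially.
\end{lemma}

\begin{proof}
A deformation of type $Y'$ restricts to a $G$-invariant deformation of type $Y$, since restriction of local characters corresponds to the norm. Conversely, let $r$ be a $G$-invariant deformation of type $Y$. For $\sigma\in\cG_\Q$ there is a matrix $r(\sigma)$ with $r(\sigma g\sigma^{-1})=r(\sigma)r(g)r(\sigma)^{-1}$ for all $g\in\cG_F$, unique up to a scalar. As $p$ is odd, there is exactly one choice which lifts $\bar\rho(\sigma)$ and has determinant $\det\rho(\sigma)$. By this uniqueness we obtain a homomorphism, and it is the only extension of $r$ to a deformation of $\bar\rho$ with determinant $\det\rho$. The $G_\fp$-stable line is unique, hence stable under $G_{\Q_p}$, and the character on the quotient is trivial on $Y'$.
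\end{proof}

For $F=\Q_n$, and likewise for $\Q_\infty$, put
$$\cS(F)=\ker\bigl(H^1(\cG_F,W)\to H^1(G_\fp,W/W^0)\bigr).$$
The module $W/W^0$ has no inertia invariants, even over $\Q_\infty$. So a class $c\in\cS(F)$ comes locally from a unique class in $H^1(G_\fp,W^0)$. Denote the image of the latter in $H^1(G_\fp,W^0/W^+)=\Hom(G_\fp,K/\cO)$ by $w(c)$, and set
$$\Sel_n=\{c\in\cS(\Q_n):w(c)\text{ is unramified}\}\qquad(0\le n\le\infty).$$
Then $\Sel_\infty$ is Greenberg's Selmer group with the conditions above $S$ dropped. Its dual $X^S$ is a finitely generated $\Lambda$-module.

\begin{lemma}\label{selmer}
\begin{enumerate}
\item Let $Y$ be open in $\cU$. Then $C_Y$ is finite if and only if $\Sel_n$ is, and in that case $\ord C_Y=\ord\Sel_n+\ord[\cU:Y]$.
\item Let $X_0\subset X^S$ be the annihilator of $\Sel_0$, and put $\nu_n=(\gamma^{p^n}-1)/(\gamma-1)$ for a generator $\gamma$ of $\Gamma$. Then $\Sel_n$ is dual to $X^S/\nu_nX_0$.
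\end{enumerate}
\end{lemma}

\begin{proof}
1. By the usual description of tangent spaces [Wi2, Ch.~1], $C_{\{1\}}$ is dual to $\cS(F)$, and $z\mapsto\xi(z)-1$ defines a map $\cU\otimes\cO\to C_{\{1\}}$ which is dual, up to sign, to $c\mapsto w(c)|\cU$. The module $C_Y$ is the cokernel of its restriction to $Y\otimes\cO$. In particular $C_\cU$ is dual to $\Sel_n$, and the assertion about finiteness follows. By the Euler characteristic formulae, $H^1(\cG_F,W)$ has corank at least $2d$ and $H^1(G_\fp,W/W^0)$ has corank $d$. So $C_{\{1\}}$ has rank at least $d$. If $C_\cU$ is finite, the map $\cU\otimes\cO\to C_{\{1\}}$ is therefore injective, and the formula follows.

2. As $H^0(\Q_\infty,W)=0$, and $W/W^0$ has no local invariants over $\Q_\infty$, restriction identifies $\cS(F)$ with the invariants of $\gamma^{p^n}$ in $\cS(\Q_\infty)$. Corestriction to $\Q$ then becomes $\nu_n$. A class $c\in\cS(F)$ lies in $\Sel_\infty$ exactly if $w(c)$ vanishes on the kernel of the reciprocity map $\cU\to\Gal(\Q_\infty/F)$. The element $1+p\in\cU$ maps to a generator, and $w(c)(1+p)=w(\cor c)(1+p)$. Hence $c\in\Sel_n$ if and only if $c\in\Sel_\infty$ and $\nu_nc\in\Sel_0$. The last condition already forces a class in $\Sel_\infty$ to be fixed by $\gamma^{p^n}$. So $\Sel_n=\{c\in\Sel_\infty:\nu_nc\in\Sel_0\}$, which is the claim.
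\end{proof}

The only input from the Taylor--Wiles method is the following result over $\Q$. Let $H^1_S(\Q,W)$ be the group of classes in $H^1(\cG_\Q,W)$ which satisfy the Bloch--Kato condition $H^1_f$ at $p$. Under our standing hypotheses it is finite, and
\begin{equation}\label{dfg}
\ord H^1_S(\Q,W)=\ord\frac{L^S(1,\ad f)}{\pi^{k+1}\Omega^+\Omega^-}\,.
\end{equation}
This is [DFG, Theorem 0.2], which gives the length as that of $\cO$ modulo the $S$-congruence ideal, combined with the evaluation of that ideal in the same paper. See [KO] for a further account.

\begin{lemma}\label{base}
$\Sel_0$ is finite and $\ord\Sel_0\le\ord\Theta_0$.
\end{lemma}

\begin{proof}
Let $L\subset H^1(\Q_p,W)$ be the local condition defining $\Sel_0$, let $L_{\rm div}$ be its maximal divisible submodule, and put $V=\ad^0\rho\otimes K$. The elements of $L_{\rm div}$ come from classes in $H^1(\Q_p,V)$ which die in $H^1(I_p,V/V^+)$. The corresponding extensions of $K$ by $V$ are ordinary, hence semistable [PR], so these classes lie in $H^1_g$. Moreover $H^1_g=H^1_f$, since $\alpha/\beta\ne p^{\pm1}$ by comparison of complex absolute values. Thus $L_{\rm div}\subset H^1_f(\Q_p,W)$. By (\ref{dfg}) and (\ref{periods}) it remains to show that $\ord(L/L_{\rm div})\le\ord(1-p^{k-2}\alpha^{-2})$.

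The Tate dual of $W^+$ is $\cO(\vartheta)$, where $\vartheta$ is the $(2-k)$-th power of the cyclotomic character times the unramified character with value $\alpha^2$. As $\vartheta\ne1$, we have $H^2(\Q_p,W^+)=0$ and hence an exact sequence $H^1(\Q_p,W^+)\to L\to K/\cO\to0$. So $L/L_{\rm div}$ is a quotient of $H^1(\Q_p,W^+)$ modulo its divisible part. By local duality the latter is dual to $H^1(\Q_p,\cO(\vartheta))_{\rm tors}=H^0(\Q_p,K/\cO(\vartheta))$. This group is isomorphic to $\cO/(\alpha^2-1)$ if $k=2$, and it is zero if $2<k<p$.
\end{proof}

\section{Eisenstein series}

Let $\A$ be the ad\`ele ring of $F$. The prime $\fp$ is generated by the norm of $1-\zeta$, for $\zeta$ a primitive $p^{n+1}$-th root of unity. So the different has a totally positive generator $\delta$, of norm $D$. Let $e=\prod e_\ell$ be the standard character of $\A_\Q/\Q$, with $e_\infty(x)=\exp(2\pi ix)$. Then $\mathbf e(x)=e(\tr(x/\delta))$ has conductor $\fo_v$ at each finite place $v$.

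We regard holomorphic Hilbert modular forms $\varphi$ of parallel weight $m$ as functions on $\GL_2(F)\backslash\GL_2(\A)$ with central character of finite order. Their coefficients $c(\,\cdot\,,\varphi)$ are the functions on the finite id\`eles given, for $y_\infty\gg0$, by
$$\varphi\sm yx01=\text{constant term}+|y|^{m/2}\sum_{\nu\gg0}c(\nu y_{\rm fin},\varphi)\,\mathbf e(\nu x)\exp(-2\pi\tr(\nu y_\infty/\delta))\,.$$
For a normalized newform, $c(y,\varphi)$ is the classical coefficient at the ideal $y\fo$. If $\varphi$ is fixed by $\sm1{\fo_\fp}01$ and $0\ne z\in\fo_\fp$, then right translation at $\fp$ defines
$$U_z\varphi=|z|^{1-m/2}\sum_{j\bmod z}\sm zj01\varphi\,,\qquad V\varphi=p^{-m/2}\sm{\varpi_\fp^{-1}}001\varphi\,,$$
where $\varpi_\fp$ is a uniformizer. We have $c(y,U_z\varphi)=c(yz,\varphi)$ for $y_\fp\in\fo_\fp$, and $c(y,V\varphi)=c(y/\varpi_\fp,\varphi)$. In particular, $U_p$ always means $U_z$ with $z=p$.

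\medskip\noindent\emph{The series of weight $1$.} Via the norm, $\psi_\pm$ define id\`ele class characters of $F$; let $\omega$ be their product, which is totally odd. Take the Eisenstein series of weight $1$ attached to $(\psi_+,\psi_-)$ [Sh, Proposition 3.4] and remove its Euler factors above $S$. The resulting form $E$ has level $M$ and central character $\omega$, and
$$c(y,E)=\sum_{\fa\fb=y\fo}\psi_+(N\fa)\psi_-(N\fb)$$
if $y\fo$ is integral and prime to $M$, while $c(y,E)=0$ otherwise. Let $Y\subset\cU$ be open and put $\tilde Y=\mu_{p-1}Y$. Integrating the translates $\sm1x01E$, $x\in F_\fp$, against the Fourier transform of the characteristic function $1_{\tilde Y}$ gives a form $E_Y$ with constant term $0$ and
$$c(y,E_Y)=1_{\tilde Y}(y_\fp)\,c(y,E)\,.$$

\noindent\emph{The series of weight $k-1$.} Local additive and multiplicative measures give $\fo_v$ and $\fo_v^\times$ volume $1$, and are $dx$ and $dx/|x|$ at the real places. Thus $D^{-1/2}\prod dx_v$ gives $\A/F$ volume $1$. For a Schwartz function $\Phi$ on $\A^2$ let $\mathsf E(\Phi,\omega,s)$ be the Eisenstein series [Ja, \S19] formed with the section
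$$h(g)=|\det g|^s\int_{\A^\times}\Phi((0,t)g)\,|t|^{2s}\omega(t)\,d^\times t\,.$$
At the real places take $\Phi_v=(x_2-ix_1)^{k-1}\exp(-\pi x_1^2-\pi x_2^2)$. At the finite places take $\Phi_v=\Phi_1(x_1)\Phi_2(x_2)$, where
$$(\Phi_1,\Phi_2)=(1_{\fo_v},1_{\fo_v})\ \text{ if }v\nmid M\,,\qquad(\Phi_1,\Phi_2)=(1_{M\fo_v},\,\omega_v^{-1}1_{\fo_v^\times})\ \text{ if }v\mid M\,.$$
At $s=(k-1)/2$ the series is a holomorphic form of weight $k-1$, level $M$ and central character $\omega^{-1}$.\footnote{For $k=2$ this value, and the integrals below, are obtained by analytic continuation in $s$.} Its Whittaker function is $D^{-1/2}\prod_v\int h_v\sm0{-1}yx\,\mathbf e_v(-x)\,dx$. With $m=k-1$, a real place contributes
$$\pi^{-m}\Gamma(m)\,y^{m/2}\int_{\mathbb R}(x+iy)^{-m}\exp(-2\pi ix/\delta_v)\,dx=(-2i)^m\delta_v^{1-m}y^{m/2}\exp(-2\pi y/\delta_v)\,.$$
At a finite place $v\ne\fp$, replacing $\mathbf e_v$ by $e_\ell\circ\tr$ changes the integral only by the root of unity $\omega_v(\delta)^{\pm1}$. Hence there is a $p$-adic unit $u_F$ such that
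\begin{equation}\label{norml}
E^\dagger=u_F\,D^{k-3/2}\,\mathsf E\bigl(\Phi,\omega,\tfrac{k-1}2\bigr)\qquad\text{has}\qquad c(y,E^\dagger)=\prod_\ell c_\ell(y_\ell)\,,
\end{equation}
with the following factors. At $p$ we have $c_p(y)=\sum_{0\le i\le v_\fp(y)}(p^{k-2}\omega(\fp)^{-1})^i$. For $\ell\ne p$ and $F_\ell=F\otimes\Q_\ell$ we have
\begin{equation}\label{local}
c_\ell(y)=\sum_{u\in F_\ell^\times/\fo_\ell^\times}\Phi_1(y/u)\,|u|^{2-k}\omega(u)^{-1}\int_{F_\ell}\Phi_2(x)\,e_\ell(-\tr ux)\,dx\,.
\end{equation}
Only finitely many $u$ contribute, all of them in $M^{-1}\fo_\ell$, and so $c_\ell(y)\in\cO$.

\medskip
The form that we need is
$$g_Y=E_Y\,E^\dagger.$$
It has weight $k$ and trivial central character.

\begin{lemma}\label{cong}
Let $Y$ be open and $G$-stable, put $Y'=Y\cap\Q_p$, and let $g_{Y'}$ be the corresponding form over $\Q$. Let $y$ be a finite id\`ele of $F$ with $y_\fp\in\fp$. Then $c(y,g_Y)\in\cO$ and $c(\sigma y,g_Y)=c(y,g_Y)$ for all $\sigma\in G$. If $y$ is an id\`ele of $\Q$, then
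$$c(y,g_Y)\equiv c(y,g_{Y'})^d.$$
\end{lemma}

\begin{proof}
The form $E_Y$ has no constant term and $c(y,E_Y)=0$. So constant terms do not contribute to $c(y,g_Y)$, and
$$c(y,g_Y)=\sum_{0\ll\nu\ll1}1_{\tilde Y}(\nu y_\fp)\;c(\nu y,E)\prod_{\ell\ne p}c_\ell((1-\nu)y_\ell)\,.$$
The factor $c_p$ has been dropped because $(1-\nu)y_\fp$ is a unit whenever $\nu y_\fp$ is. The sum is finite, and each factor is an $\cO$-valued $G$-invariant function of its argument. This gives the first two assertions.

For rational $y$ apply (\ref{orbit}) to the sum over $\nu$, whose fixed points are the $\nu\in\Q$. It suffices to show that, at a rational argument, each factor is congruent to the $d$-th power of its counterpart over $\Q$. For $1_{\tilde Y}$ this holds as $\tilde Y\cap\Q_p=\tilde Y'$.

For $c(\,\cdot\,,E)$ we only need integral arguments prime to $Mp$. The $G$-stable ideals prime to $p$ are the $a\fo$ with $a\in\Z$, and $\psi_\pm(N(a\fo))=\psi_\pm(a)^d$ for $a>0$. So (\ref{orbit}) applies again.

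In (\ref{local}) the $G$-fixed classes $u$ are represented by the powers of $\ell$, since $\ell$ is unramified. For such a $u\in M^{-1}\Z_\ell$ the integral is $\ell^{-jd}$ times a sum over $\fo/\ell^j$, for $j$ large, and the fixed points of $\fo/\ell^j$ are $\Z/\ell^j$. For rational $y$, $u$ and $x$, each factor in (\ref{local}) is exactly the $d$-th power of its counterpart over $\Q$. Two more applications of (\ref{orbit}) finish the proof.
\end{proof}

Let $\Pi$ be the base change of $f$ to $F$ [La], which is cuspidal. We use the letter $\ve$ also for the system of eigenvalues in which $T_v$, for $v\nmid Mp$, acts as on $\Pi$ and $U_z$ acts as $\alpha^{v_\fp(z)}$. For a form $\varphi$ of weight $k$ with trivial central character, which has level $M$ away from $\fp$ and is fixed by $\sm1{\fo_\fp}01$, put
$$\{\varphi\}=c(1,\ \text{component of $\varphi$ in the generalized $\ve$-eigenspace})\,.$$

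\begin{proposition}\label{rankin}
$\Theta_n\ne0$, and \ $\{g_Y\}\sim\bigl([\cU:Y]\,\Theta_n\bigr)^{-1}$.
\end{proposition}

\begin{proof}
1. \emph{The factor at $\fp$.} For $z\in\cU$ we have $\{U_z\varphi\}=\{\varphi\}$ and $U_zg_Y=(U_zE_Y)E^\dagger$. Summing over $z\in\cU/Y$ gives $[\cU:Y]\{g_Y\}=\{g_\cU\}$.

The next computation is standard (compare [DR, \S4]). Write $U=U_{\varpi_\fp}$. The roots of the Hecke polynomials of $E$ and $E^\dagger$ at $\fp$ are
$$\gamma_1,\gamma_2=\psi_+(p),\ \psi_-(p)\qquad\text{and}\qquad\gamma'_1,\gamma'_2=1,\ p^{k-2}(\psi_+\psi_-)(p)^{-1}.$$
Let $s,s'$ be their sums and $t,t'$ their products, so that $tt'=p^{k-2}$. Then $UE=sE-tVE$, $UE^\dagger=s'E^\dagger-t'VE^\dagger$ and $E_\cU=(1-sV+tV^2)E$. Moreover $U(V\varphi_1\cdot\varphi_2)=\varphi_1\cdot U\varphi_2$, $\{U\varphi\}=\alpha\{\varphi\}$ and $\{V\varphi\}=\alpha^{-1}\{\varphi\}$. For $z_j=\{V^jE\cdot E^\dagger\}$ and $z'=\{E\cdot VE^\dagger\}$ we obtain
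$$\alpha z_1=s'z_0-t'z'\,,\qquad\alpha z'=sz_0-tz_1\,,\qquad\alpha z_2=s'z_1-t'\alpha^{-1}z_0\,.$$
Solving these equations gives
$$\{g_\cU\}=z_0-sz_1+tz_2=\frac{\prod_{i,j}(1-\gamma_i\gamma'_j\alpha^{-1})}{1-tt'\alpha^{-2}}\,z_0=\frac{e_p(\psi_+)e_p(\psi_-)}{1-p^{k-2}\alpha^{-2}}\,z_0\,.$$
Let $g^\Pi$ be the projection of $EE^\dagger$ to $\Pi$. It is spherical at $\fp$, so $z_0=(1-\beta/\alpha)^{-1}c(1,g^\Pi)$. In view of Lemmas \ref{chars} and \ref{units} it remains to prove
\begin{equation}\label{rs}
c(1,g^\Pi)\sim D^{k-3}\,\pi^{(3-k)d}\,\frac{B_F}{L^S(1,\ad\Pi)}\,.
\end{equation}

\noindent
2. \emph{The global integrals.} Let $\varphi\in\Pi$ be the normalized newform with its Euler factors above $S$ removed. It has level $M$, and its Kirillov function at $v\mid M$ is $1_{\fo_v^\times}$. The invariant inner product on a Kirillov model is that of $L^2(F_v^\times)$, and $g^\Pi$ is fixed by $\sm{\fo_v^\times}001$. Hence $c(1,g^\Pi)=\langle EE^\dagger,\varphi\rangle/\langle\varphi,\varphi\rangle$.

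Let $\Phi^\circ$ be defined like $\Phi$, but with the factors $(x_2-ix_1)^{k-1}$ and $\omega_v^{-1}$ left out. We unfold $\langle E\,\mathsf E(\Phi,\omega,s),\varphi\rangle$ and $\langle\varphi\,\mathsf E(\Phi^\circ,1,s),\varphi\rangle$ into products of local integrals [Ja, \S19]. In both cases we use the local measures $|y|^{-1}d^\times y\,d\kappa$ in the coordinates $\sm y001\kappa$, with $d\kappa$ of total mass $1$.

The finite places $v\nmid M$ give the Rankin--Selberg Euler factors. At $v\mid M$ the restriction of either section to $\GL_2(\fo_v)$ is supported on the subgroup $K_0(M)_v$ of matrices which are upper triangular modulo $M$, and the local integral is the volume of that subgroup. Let $\kappa_M$ be the product of these volumes. The real places give Gamma integrals. We find
\begin{align*}
\bigl\langle E\,\mathsf E(\Phi,\omega,\tfrac{k-1}2),\varphi\bigr\rangle&=\kappa_M\bigl(\Gamma(k-1)^2(4\pi^2)^{1-k}\bigr)^d\,D^{k-1}\,B_F\,,\\
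\bigl\langle\varphi\,\mathsf E(\Phi^\circ,1,s),\varphi\bigr\rangle&=\kappa_M\Bigl(\frac{\Gamma(s)\Gamma(s+k-1)}{\pi^s(4\pi)^{s+k-1}}\Bigr)^dD^{s+k-1}\,\zeta_F^S(s)\,L^S(s,\ad\Pi)\,.
\end{align*}
By Poisson summation the residue of $\mathsf E(\Phi^\circ,1,s)$ at $s=1$ is $\frac12\mathrm{vol}(\A^1/F^\times)\,\widehat{\Phi^\circ}(0)$. Here
$$\mathrm{vol}(\A^1/F^\times)=D^{1/2}\,\mathrm{Res}_{s=1}\zeta_F\,,\qquad\widehat{\Phi^\circ}(0)=D^{-1}M^{-d}\prod_{v\mid M}(1-Nv^{-1})\,,$$
so the residue is $\frac12D^{-1/2}M^{-d}\,\mathrm{Res}_{s=1}\zeta_F^S$. Thus $L^S(1,\ad\Pi)\ne0$ and, since $p>k$,
$$\langle\varphi,\varphi\rangle\sim\kappa_M\,\pi^{-(k+1)d}D^{k+1/2}L^S(1,\ad\Pi)\,.$$
By (\ref{norml}) we have $\langle EE^\dagger,\varphi\rangle\sim\kappa_M\,\pi^{(2-2k)d}D^{2k-5/2}B_F$. The quotient of the two is (\ref{rs}).
\end{proof}

\section{Proof of the theorems}

\begin{proposition}\label{cnf}
For every $n\ge0$ the group $\Sel_n$ is finite, and $\ord\Sel_n=\ord\Theta_n$.
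\end{proposition}

\begin{proof}
By the normal basis theorem and the $p$-adic exponential, $\cU$ has an open $G$-stable subgroup $Y\simeq\Z_p[G]$. It satisfies $Y\cap\Q_p=Y^G=N_{F/\Q}Y$, so Lemmas \ref{descent} and \ref{cong} refer to the same group $Y'$. We shall apply Proposition \ref{ascent} to $R=R_Y$ and $R'=R_{Y'}$. A prime will mark the analogue for $(\Q,Y')$ of an object attached to $(F,Y)$.

\smallskip\noindent
1. \emph{The Hecke algebra.} For large $j$ the form $g_Y$ is fixed by $K_0(M)$ away from $\fp$, and at $\fp$ by the group of $\sm{a_1}{*}{a_3}{a_4}\in\GL_2(\fo_\fp)$ with $a_3\in\fp^j$ and $a_1/a_4\in\tilde Y$. Consider the forms of weight $k$, trivial central character and this level. The operators $T_v$, for $v\nmid Mp$, and $U_z$ on them generate a commutative $\cO$-algebra $\bh$, which is finite and flat. Let $\fm$ be the maximal ideal containing $\ker\ve$, and $e_\fm$ its idempotent.

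Each system of eigenvalues of $\bh$ has a Galois representation of $\cG_F$ with determinant $\det\rho$ and trace $T_v$ at $\Frob_v$, which is reducible unless the system is cuspidal. If the system is cuspidal and $U_p$ is a unit, then the restriction to $G_\fp$ has the quotient character $z\mapsto U_z$ [Wi1, Hi2].

Hence only cusp forms contribute to $\bh_\fm$, and the $T_v$ are semisimple on these. The $U_z$ are semisimple in $\bh_\fm$ as well. Indeed, on a local component at $\fp$ the operator $U_p$ has at most two nonzero eigenvalues, counted with multiplicity, and if there are two, then their product is $p^{d(k-1)}$. So $\bh_\fm$ is reduced.

By [Ca] the Galois representations combine into a deformation of $\bar\rho$ over $\bh_\fm$. Diagonalize an element of $I_\fp$ with distinct eigenvalues under $\bar\rho$. In the resulting basis, suitably ordered, $G_\fp$ is upper triangular with quotient character $z\mapsto U_z$ at every point of characteristic zero, and hence over $\bh_\fm$. Since $U_z=1$ for $z\in Y$, we get a surjection $R\to\bh_\fm$ compatible with $\ve$.

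\smallskip\noindent
2. \emph{The variables.} Frobenius elements of primes of degree one are dense in $\cG_F$. So there is a finite set $Q$ of primes $\ell\nmid Mp$, all split completely in $F$, such that
$$P\to R\,,\qquad x_{\ell,\sigma}\mapsto\tr(\Frob_{\sigma v_\ell})-a_\ell$$
is surjective; here $v_\ell$ is a chosen prime above $\ell$. This map is $G$-equivariant and compatible with $\ve$. By Lemma \ref{descent}, $R'$ is the ring so denoted in \S1. In the Hecke algebras, $x_{\ell,\sigma}$ acts as $T_{\sigma v_\ell}-a_\ell$ and $x_\ell$ as $T_\ell-a_\ell$.

Let $\fn$ be a maximal ideal of $\bh$ with residual representation $\bar\rho|\cG_F$ and with $U_p\notin\fn$. The character $z\mapsto U_z\bmod\fn$ is a constituent of $\bar\rho|G_\fp$. It is trivial on $\mu_{p-1}$ and on the pro-$p$ group $\cU$, so it is the unramified constituent. Hence $\fn=\fm$. The same holds for $\bh'$. There it is enough to know the residual representation on $\cG_F$, since $G$ has no nontrivial characters in characteristic $p$.

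After enlarging $Q$ we may therefore assume that each maximal ideal of $\bh$ other than $\fm$ contains $U_p$ or fails to contain some $x_{\ell,\sigma}$, and similarly for $\bh'$. Choose a finite field $\mathbb F$ containing all residue fields of $\bh$ and $\bh'$, and put $b_0=\prod_{\ell\in Q}(1-x_\ell^{|\mathbb F|-1})$. Then
\begin{equation}\label{idem}
e_\fm=\lim_{r\to\infty}(U_p\Nm b_0)^{r!}\,,\qquad e_{\fm'}=\lim_{r\to\infty}(U_p\,b_0)^{r!}.
\end{equation}

\noindent
3. \emph{The linear forms.} For $t\in R$ and $t'\in R'$ put
$$J(t)=c(1,t\,e_\fm\,g_Y)\,,\qquad J'(t')=c(1,t'e_{\fm'}\,g_{Y'})\,.$$
These forms are continuous, as they factor through $\bh_\fm$ and $\bh'_{\fm'}$. For $r\ge1$ and $t\in\bh$ put $J_r(t)=c(1,t\,U_p^r\,g_Y)$. This is an $\cO$-linear combination of coefficients $c(y,g_Y)$ with $y_\fp\in\fp$, so it lies in $\cO$ by Lemma \ref{cong}. By (\ref{idem}), $J$ takes values in $\cO$, and so does $J'$.

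The classical operators $T(\fb)$, for ideals $\fb$ supported above $Q$, form a basis of $\cO[x_{\ell,\sigma}]$ which is permuted by $G$. We have $J_r(T(\fb))=c(y,g_Y)$, where $y$ generates $\fb$ above $Q$, equals $p^r$ at $\fp$, and equals $1$ elsewhere. Likewise the $T(m)$, for positive integers $m$ supported on $Q$, form a basis of $\cO[x_\ell]$, and $\Nm T(m)=T(m\fo)$ because the primes in $Q$ split completely. So Lemma \ref{cong} shows that $J_r$ is $G$-invariant on $\cO[x_{\ell,\sigma}]$ and that $J_r(\Nm T(m))\equiv J'_r(T(m))^d$. By Lemma \ref{basis} we have $J_r(\Nm b)\equiv J'_r(b)^d$ for every polynomial $b$.

Now replace $r$ by $r!$ and $b$ by $b_0^{r!}b$, and pass to the limit using (\ref{idem}). This gives $J(\Nm b)\equiv J'(b)^d$. In the same way $J$ inherits $G$-invariance from the $J_r$, since $\Nm b_0$ is invariant. So condition (i) of Proposition \ref{ascent} holds.

\smallskip\noindent
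4. \emph{Conclusion.} If $t\in R$ annihilates $\wp$, then it kills every eigenspace of $\bh_\fm$ except that of $\ve$, on which it acts by $\ve(t)$. So (ii) holds with $Z=\{g_Y\}$ and $Z'=\{g_{Y'}\}$. By Lemmas \ref{selmer} and \ref{base}, and by Proposition \ref{rankin} over $\Q$,
$$\ord C'=\ord\Sel_0+\ord[\cU':Y']\le\ord\Theta_0+\ord[\cU':Y']=-\ord Z'\,,$$
which is (iii). We conclude that $C_Y$ is finite and, by Proposition \ref{rankin} over $F$, that
$$\ord C_Y=-\ord Z=\ord\Theta_n+\ord[\cU:Y]\,.$$
Lemma \ref{selmer} turns this into the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Proposition \ref{cnf} and Lemma \ref{selmer}, $X^S/\nu_nX_0$ is finite for all $n\ge0$. So $X^S$ is torsion, and so is its quotient $X$. The submodule $X_0$ has finite index in $X^S$, and Iwasawa's growth formula [Wa, \S13.3] gives
$$\ord\Sel_n=\mu(X^S)p^n+\lambda(X^S)n+O(1)\,.$$
For $\ell\in S$ let $\mathcal P_\ell\in\Lambda$ interpolate the reciprocal Euler factors at $\ell$ of $L(1,\ad f\otimes\chi^{-1})$, and put $\cL^S=\cL\prod_{\ell\in S}\mathcal P_\ell$. Multiply (\ref{interp}) over the nontrivial $\chi\in\hat G$. The product of the conductors is $D$, and so is the product of the $\tau(\chi)^2$. Hence $\prod_{\chi\ne1}\chi(\cL^S)\sim\Theta_n/\Theta_0$, which is nonzero. The Weierstrass preparation theorem now gives
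$$\ord\Theta_n=\mu(\cL^S)p^n+\lambda(\cL^S)n+O(1)\,.$$
By Proposition \ref{cnf}, $X^S$ and $\cL^S$ have the same invariants.

Finally, $X$ is torsion and $H^0(\Q_\infty,W(1))=0$ by our hypothesis on $\bar\rho$. In this situation [GV, Corollary 2.3 and Proposition 2.4] say that the invariants of $X^S$ exceed those of $X$ by the invariants of $\prod_{\ell\in S}\mathcal P_\ell$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The main theorem of [LZ2, \S2.6] concerns a newform of weight at least $2$ and trivial character, and a prime $p$ not dividing its level; for $p\ge5$ it reads as follows. If the form is ordinary and $p$-distinguished, if $K=\Q_p(a_n:n\ge1)$ is unramified, and if $\rho(G_{\Q^{\rm ab}})=\SL_2(\cO)$, then $X^*$ is torsion and $\mathrm{char}(X^*)$ divides $p^t\cL$ for some $t$. Our $f$ is $p$-distinguished because $p-1\nmid k-1$. So $p^t\cL=\mathcal F\mathcal H$, with $\mathcal F$ a generator of $\mathrm{char}(X^*)$ and $\mathcal H\in\Lambda$.

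Both $X$ and $X^*$ are torsion. By Greenberg's duality theorem [Gr, Theorem 2] their characteristic ideals correspond under the involution $\gamma\mapsto\gamma^{-1}$, so they have the same invariants. Theorem \ref{A} then gives $\lambda(\mathcal H)=0$ and $\mu(\mathcal H)=t$. Thus $\mathcal H$ is $p^t$ times a unit, and $\cL\Lambda=\mathcal F\Lambda$.
\end{proof}

\section{About the hypotheses}

The additional hypotheses of Theorem \ref{B} enter only through [LZ2]. Under the standing hypotheses alone, Theorem \ref{A} shows that either one of the two divisibilities, known only in $\Lambda\otimes K$, implies the integral main conjecture. The restriction $k<p$ is needed for the results (\ref{periods}) and (\ref{dfg}) in the form quoted, and it is also used in Lemmas \ref{chars} and \ref{base} and to ignore Gamma factors.

We make no claim about the twists of $\ad f$ by nontrivial even powers of the Teichm\"uller character. They would require base change to subfields of $\Q(\mu_p)$, whose degree is prime to $p$, and there the congruence (\ref{orbit}) is not available.

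\end{document}
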